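# The full Toeplitz algebra of a bounded symmetric domain: classification, ideals and automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of the C\*-algebra generated by all Toeplitz operators with bounded symbols on a standard weighted Bergman space of a bounded symmetric domain. Two such algebras are isomorphic if and only if the domains are biholomorphic, whatever the weights. We find all closed ideals and show that the Berezin transform decides membership in each of them. On the unit ball we compute the K-theory and prove that the outer automorphism group is the group of orientation-preserving quasisymmetric homeomorphisms of the sphere.

## 1. Introduction

Let $\Omega=\prod_i\Omega_i$ be a bounded symmetric domain, with each irreducible factor in its Harish-Chandra realization. Let $h_i$ be the Jordan triple determinant of $\Omega_i$ and $p_i$ its genus. A *weight* is a tuple $\lambda=(\lambda_i)$ with all $\lambda_i>-1$. Put $h^\lambda=\prod_i h_i(z,z)^{\lambda_i}$, and let $A^2_\lambda$ be the Bergman space of the probability measure $dv_\lambda=c_\lambda h^\lambda dv$. On the ball $\mathbb B^n$ we have $h(z,z)=1-|z|^2$ and $p=n+1$.

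The *full Toeplitz algebra* $\mathcal T=\mathcal T_\lambda(\Omega)$ is the C\*-algebra generated by the Toeplitz operators $T_f$, $f\in L^\infty(\Omega)$. We use the following notation.

- $k_z$ is the normalized reproducing kernel, and $\tilde A(z)=\langle Ak_z,k_z\rangle$ is the Berezin transform.
- $\beta$ is the Bergman distance, $D(z,R)$ is the open $\beta$-ball, and $N_R(E)$ is the open $R$-neighbourhood of $E$.
- BUC is the algebra of bounded $\beta$-uniformly continuous functions.

### Previous results

Bauer, Hagger and Vasilevski [BHV] describe the irreducible representations and the index theory of several Toeplitz C\*-algebras on the ball. Their description is complete for symbols of vanishing oscillation. For BUC symbols it is partial, because the full Toeplitz algebra then occurs as a quotient, for infinitely many weights. The main known facts about the full algebra are these.

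- **Compactness.** On the ball, $A$ is compact if and only if $A\in\mathcal T$ and $\tilde A$ vanishes at the boundary (Axler–Zheng [AZ] for sums of products on the disc; Suárez [Su2] and Mitkovski–Suárez–Wick [MSW] in general). Following work of Engliš [En], Hagger [Ha] proved this for irreducible domains of rank $r$ and root multiplicity $a$ when $\lambda>(r-1)a/2-1$.
- **Density.** Toeplitz operators are norm dense in $\mathcal T$ on the ball (Xia [Xi]), and on irreducible domains under the same restriction on $\lambda$ (Dewage [De]; see also [DDO]). This restriction excludes the unweighted Bergman space of every higher-rank irreducible domain except the three-dimensional Lie ball.
- **Ideals.** On the ball, $\mathcal T$ equals its commutator ideal [Su1, Le1], and a family of proper ideals is constructed in [Le2]. Related results, particularly on the Fock space, are in [BF, Fu, WZ].
- **Weights.** On the ball, the algebra generated by radial Toeplitz operators is independent of the weight [BHYV].

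To my knowledge, the isomorphism class, ideal lattice, K-theory and automorphism group of $\mathcal T$ have not been determined before, even on the disc.

### New results

Theorems A and B hold for all bounded symmetric domains and all weights.

**Theorem A (classification).** *The C\*-algebras $\mathcal T_\lambda(\Omega)$ and $\mathcal T_{\lambda'}(\Omega')$ are isomorphic if and only if $\Omega$ and $\Omega'$ are biholomorphic. On the ball, the unitary matching the normalized monomial bases carries $\mathcal T_\lambda$ onto $\mathcal T_{\lambda'}$.*

A *coarse ideal* is a nonempty family $\mathcal F$ of subsets of $\Omega$ that is closed under taking subsets, finite unions and neighbourhoods $N_R$. Let $\mathcal I_{\mathcal F}$ be the norm closure of the set of $T_f$ with $f\in L^\infty$ vanishing outside a member of $\mathcal F$.

**Theorem B (structure and ideals).**

1. *$\mathcal T$ is the norm closure of $\{T_f:f\in\mathrm{BUC}\}$.*
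2. *The map $\mathcal F\mapsto\mathcal I_{\mathcal F}$ is an order isomorphism from the coarse ideals onto the closed two-sided ideals of $\mathcal T$, and*
$$\mathcal I_{\mathcal F}=\big\{A\in\mathcal T:\ \{|\tilde A|>\varepsilon\}\in\mathcal F\text{ for every }\varepsilon>0\big\}.\tag{1}$$
3. *$\mathcal T$ is nuclear and contains two isometries with orthogonal ranges. It has no tracial state and is not of type I.*

When $\mathcal F$ consists of the $\beta$-bounded sets, (1) is the compactness theorem, now with no restriction on the weight.

Give the sphere $\partial\mathbb B^n$ the Korányi metric $|1-\langle\zeta,\eta\rangle|^{1/2}$. Let $\mathrm{QS}^+$ be its group of orientation-preserving quasisymmetric homeomorphisms. Let $\mathrm{Lip}$ be the additive group of real $\beta$-Lipschitz functions on $\mathbb B^n$.

**Theorem C (K-theory and automorphisms).**

1. *On the ball, $K_0(\mathcal T)\cong\mathbb Z$ with generator $[1]$, and $K_1(\mathcal T)\cong\mathrm{Lip}/(\mathrm{Lip}\cap L^\infty)$. In particular, the matrix algebras $M_j(\mathcal T)$ are pairwise non-isomorphic.*
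2. *On the ball, each automorphism $\alpha$ of $\mathcal T$ determines a unique homeomorphism $\sigma_\alpha$ of the sphere such that $\alpha(T_f)-T_{f'}$ is compact whenever $f,f'\in C(\overline{\mathbb B^n})$ and $f'=f\circ\sigma_\alpha^{-1}$ on the sphere. The map $\alpha\mapsto\sigma_\alpha$ induces an isomorphism*
$$\operatorname{Out}(\mathcal T)\cong\mathrm{QS}^+.$$
3. *If $\Omega$ is irreducible of rank at least two, the natural map $\operatorname{Aut}(\Omega)\to\operatorname{Out}(\mathcal T)$ is injective, and its image has index at most two.*

Finally, consider the algebra $\boldsymbol{\mathcal T}_\lambda(1,\mathrm{BUC}(\mathbb B^{d}))$ of [BHV], where $d=n-\ell$. After multiplicities are removed, it is the C\*-algebra $\mathcal A$ generated by the sequences $(T_c^{\lambda_k})_{k\ge0}$, with $c\in\mathrm{BUC}(\mathbb B^d)$ and $\lambda_k=\lambda+\ell+k$. Let $\iota_k$ be the $k$-th coordinate map.

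**Theorem D.** *The algebra $\mathcal A$ consists exactly of the sequences $(T_c^{\lambda_k}+Z_k)_k$, where $c\in\mathrm{BUC}$ and the $Z_k\in\mathcal T_{\lambda_k}(\mathbb B^d)$ are arbitrary subject to $\|Z_k\|\to0$. Its irreducible representations are the characters of BUC and the maps $\pi\circ\iota_k$, with $\pi$ an irreducible representation of $\mathcal T_{\lambda_k}(\mathbb B^d)$.*

Since $\mathcal T$ is not of type I, an explicit list of the representations $\pi$ cannot be expected. Theorem B classifies the ideals instead.

The central step is to identify $\mathcal T$ with a full corner of a uniform Roe algebra (Proposition 3.4). The Kunze–Stein inequality replaces the Forelli–Rudin estimates, and this removes the restriction on weights. Theorems A and C also use published rigidity and K-theory theorems, which are stated where they are needed.

## 2. Band operators and density

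We use standard facts about bounded symmetric domains; see [FK, De].

The group $G=\operatorname{Aut}(\Omega)_0$ is semisimple with trivial centre. It acts on $A_\lambda^2$ by an irreducible projective unitary representation $U$, and $U_gk_z$ is a unimodular multiple of $k_{gz}$. The measure $d\mu=c_\lambda h^{-p}dv$ is invariant. Normalize Haar measure so that $g\mapsto g0$ pushes it forward to $\mu$. The Schur orthogonality relations then give
$$\int_G|\langle f,U_g\xi\rangle|^2\,dg=\|f\|^2\|\xi\|^2.\tag{2}$$
The Berezin transform is injective, and $\tilde A$ is real-analytic.

Identify $A^2_\lambda$ with a subspace $H$ of $L^2=L^2(\Omega,\mu)$ by sending $f$ to $z\mapsto\langle f,k_z\rangle$. Operators on $H$ are extended by zero. The projection $P$ onto $H$ has kernel $P(z,w)=\langle k_w,k_z\rangle$, whose modulus is $G$-invariant. With $\xi\otimes\eta=\langle\cdot,\eta\rangle\xi$, we have
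$$T_f=PM_fP=\int f(z)\,k_z\otimes k_z\,d\mu(z),\qquad U_gT_fU_g^*=T_{f\circ g^{-1}}.$$
Write $\mu_R=\mu(D(0,R))$.

A bounded operator $B$ on $L^2$ has *propagation at most $R$* if $\chi_EB\chi_F=0$ whenever $\beta(E,F)>R$. A *band operator* is one of finite propagation. Let $\mathfrak B$ be the norm closure of the band operators.

Let $\mathfrak E_0$ consist of the integral operators whose kernel $b$ is bounded and vanishes for $\beta(z,w)\ge R$, for some $R$. By Schur's test, such an operator has norm at most $\mu_R\|b\|_\infty$. Let $\mathfrak E$ be the closure of $\mathfrak E_0$.

If $B_1,B_2\in\mathfrak E_0$ and $B$ is a band operator, then $B_1BB_2$ has the bounded kernel $\langle Bb_2(\cdot,w),\overline{b_1(z,\cdot)}\rangle$ and lies in $\mathfrak E_0$. Hence
$$\mathfrak E\mathfrak B\mathfrak E\subset\mathfrak E.\tag{3}$$

The Kunze–Stein theorem [Co] states that $\|F*f\|_{L^2(G)}\le C_q\|F\|_{L^q(G)}\|f\|_{L^2(G)}$ for $1\le q<2$. Lifting functions to $G$ gives:

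**(KS)** *If $|b(z,w)|\le m(z,w)$ with $m$ symmetric and $G$-invariant, then the operator with kernel $b$ has norm at most $C_q\|m(\cdot,0)\|_{L^q(\mu)}$.*

Let $\omega_R:[0,\infty)\to[0,1]$ be the 1-Lipschitz function equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. Let $P_R\in\mathfrak E_0$ have kernel $\omega_R(\beta(z,w))P(z,w)$.

**Lemma 2.1.** *For every weight, $\|P-P_R\|\to0$ as $R\to\infty$. Thus $P\in\mathfrak E$.*

*Proof.* Since $|P(z,0)|=h^{(\lambda+p)/2}$,
$$\int|P(z,0)|^q\,d\mu=c_\lambda\int\prod_i h_i(z,z)^{q(\lambda_i+p_i)/2-p_i}\,dv.$$
For $q<2$ close to $2$, every exponent exceeds $-1$, so the integral is finite. Apply (KS) with $m=|P|\,1_{\{\beta\ge R\}}$ and use dominated convergence. ∎

The next lemma uses the operator convolution method of [Fu, De], keeping track of supports.

**Lemma 2.2.** *Let $B$ be a band operator with $B=\chi_EB$. Then $PBP$ is a norm limit of operators $T_f$ with $f\in\mathrm{BUC}$, each $f$ vanishing outside some $N_\rho(E)$.*

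*Proof.* We have $PBP=\lim_R P(P_RBP_R)P$. After enlarging $E$ to a neighbourhood, we may therefore assume that $B\in\mathfrak E_0$, with kernel $b$ vanishing unless $z\in E$ and $\beta(z,w)<R$.

For $a\in L^\infty(G)$ and a trace-class operator $S$ on $H$, define the weak integral
$$a\star S=\int_Ga(g)\,U_gSU_g^*\,dg.$$
By (2), Cauchy–Schwarz and the singular value decomposition, $\|a\star S\|\le\|a\|_\infty\|S\|_1$. Substituting $z=g0$ and $w=gy$ gives
$$PBP=\iint b(z,w)\,k_z\otimes k_w\,d\mu\,d\mu=\int_{D(0,R)}a_y\star(k_0\otimes k_y)\,d\mu(y),$$
where $|a_y(g)|=|b(g0,gy)|$.

The operators $T_\psi$, $\psi\in C_c(\Omega)$, are dense in the trace class. Indeed, $\operatorname{tr}(AT_\psi)=\int\psi\tilde A\,d\mu$, so their annihilator is zero.

The map $y\mapsto k_0\otimes k_y$ is continuous in trace norm. We can thus partition $D(0,R)$ into finitely many Borel sets $F_j$ and choose $\psi_j\in C_c(\Omega)$ with $\|k_0\otimes k_y-T_{\psi_j}\|_1<\varepsilon$ for $y\in F_j$. Put $a_j=\int_{F_j}a_y\,d\mu(y)$. Then $PBP$ is within $\varepsilon\mu_R\|b\|_\infty$ of
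$$\sum_ja_j\star T_{\psi_j}=T_f,\qquad f(z)=\sum_j\int_Ga_j(g)\,\psi_j(g^{-1}z)\,dg.$$

The function $f$ is bounded because $G$ is unimodular. It is uniformly continuous because $\int_G|\psi_j(g^{-1}z)-\psi_j(g^{-1}w)|\,dg$ is continuous, $G$-invariant in $(z,w)$, and zero on the diagonal. It has the required support because $a_j(g)=0$ unless $g0\in E$. ∎

The C\*-algebra $P\mathfrak BP$ contains every $T_f$. Lemma 2.2 with $E=\Omega$ therefore gives
$$\mathcal T=P\mathfrak BP=\overline{\{T_f:f\in\mathrm{BUC}\}}\subset\mathfrak E.\tag{4}$$
This proves Theorem B(1).

## 3. The Toeplitz algebra as a corner of a Roe algebra

A set $X\subset\Omega$ is *separated* if it is $\delta$-separated for some $\delta>0$. It is a *net* if in addition $N_R(X)=\Omega$ for some $R$. By comparing volumes, a separated set has a uniformly bounded number of points in balls of any fixed radius. The *uniform Roe algebra* $C_u^*(X)$ is the closure of the finite-propagation operators on $\ell^2(X)$.

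For projections, $\sim$ denotes Murray–von Neumann equivalence and $\precsim$ denotes equivalence to a subprojection.

A *local family* is an orthonormal family $(\xi_x)_{x\in X}$ in $L^2$, indexed by a separated set, such that the $\xi_x$ are uniformly bounded and supported in $D(x,R)$ for a fixed $R$. It defines an isometry $W:\ell^2(X)\to L^2$ and a projection $Q=WW^*\in\mathfrak E_0$. Conjugation by $W$ or $W^*$ preserves finite propagation, so
$$Q\mathfrak BQ=W\,C_u^*(X)\,W^*.$$

Suppose that two local families admit an injection $\phi:X\to X'$ of *bounded displacement*, meaning $\sup_x\beta(x,\phi x)<\infty$. Then $\sum_x\xi'_{\phi x}\otimes\xi_x$ shows that $Q\precsim Q'$ in $\mathfrak B$.

We use two kinds of local family.

**Fine families.** Let $X$ be a maximal $\delta$-separated set, $\delta\le1$. Choose a Borel partition $(E_x)$ of $\Omega$ with $D(x,\delta/2)\subset E_x\subset D(x,\delta)$. Put $\xi_x=\chi_{E_x}k_x/\|\chi_{E_x}k_x\|$, and call the projection $Q^\delta$.

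**Lemma 3.1.** *$\|(1-Q^\delta)P\|\to0$ as $\delta\to0$.*

*Proof.* Fix $R$. Let $P'$ have kernel
$$P'(z,w)=\omega_R(\beta(x,w))\,\langle k_w,k_x\rangle\langle k_x,k_z\rangle\qquad(z\in E_x).$$
Then $Q^\delta P'=P'$. The kernel of $P_R-P'$ vanishes for $\beta(z,w)\ge R+2$. Its modulus is at most
$$\delta+\|k_z-\langle k_z,k_x\rangle k_x\|=\delta+\big(1-|P(z,x)|^2\big)^{1/2}.$$
By invariance, this tends to zero uniformly as $\delta\to0$. Schur's test gives $\limsup_{\delta\to0}\|(1-Q^\delta)P\|\le\|P-P_R\|$. Now let $R\to\infty$. ∎

**Sparse families.** Let $Y$ be $L$-separated with $L>2$. Put $\kappa=v_\lambda(D(0,1))$ and $\eta_y=\kappa^{-1/2}\chi_{D(y,1)}k_y$. Circular symmetry gives $T_{\chi_{D(0,1)}}k_0=\kappa k_0$. By covariance, $(\eta_y)$ is a local family and $P\eta_y=\kappa^{1/2}k_y$. Denote its isometry by $W_Y$ and its projection by $Q_Y$.

**Lemma 3.2.** *Let $A\in\mathcal T$ and $\varepsilon>0$. There is $L$ such that $Q_YAQ_Y$ is invertible in $Q_Y\mathfrak BQ_Y$ for every $L$-separated set $Y\subset\{|\tilde A|>\varepsilon\}$.*

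*Proof.* The matrix $W_Y^*AW_Y$ has diagonal entries $\kappa\tilde A(y)$. Choose a band operator $B$ with $\|A-B\|<\kappa\varepsilon/2$. For large $L$, the matrix $W_Y^*BW_Y$ is diagonal. Hence the off-diagonal part of $W_Y^*AW_Y$ has norm at most $2\|A-B\|<\kappa\varepsilon$, and the matrix is invertible. ∎

The next lemma is a standard consequence of non-amenability; compare [Wh].

**Lemma 3.3.** *For any nets $X,Y$ there are bijections $X\to Y$ and $X\sqcup X\to Y$ of bounded displacement.*

*Proof.* Apply (KS) to the kernel $1_{\{\beta<R\}}$, with $q=3/2$. For $E$ of finite measure,
$$\mu_R\,\mu(E)\le C\mu_R^{2/3}\,\mu(E)^{1/2}\mu(N_R(E))^{1/2}.$$
Thus $\mu(N_R(E))\ge C^{-2}\mu_R^{2/3}\mu(E)$, and $\mu_R\to\infty$.

Take $E$ to be a union of disjoint balls of a fixed small radius about the points of a finite set $F\subset X$. Cover $N_R(E)$ by balls of a fixed radius centred in $Y$. This shows that $|Y\cap N_{R'}(F)|\ge2|F|$ for some $R'$ independent of $F$.

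Hall's marriage theorem now gives an injection $X\sqcup X\to Y$ of bounded displacement. By symmetry there is also one from $Y$ to $X$. The Schröder–Bernstein construction preserves bounded displacement and gives both bijections. ∎

**Proposition 3.4.** *There are a fine family, with net $X$ and isometry $W$, and an isometry $V:H\to\ell^2(X)$ with the following properties. Put $\mathcal R=C_u^*(X)$ and $e=VV^*$.*

1. *$WV\in\mathfrak E$, $e\in\mathcal R$, and $V\mathcal TV^*=e\mathcal Re$.*
2. *$1\oplus1\sim1$ over $\mathcal R$, and there is an isometry $s\in\mathcal R$ with $ss^*\le e$.*

*In particular $e$ is full, so $\mathcal T$ is Morita equivalent to $\mathcal R$.*

*Proof.* Choose $Q=Q^\delta$ with $\|(1-Q)P\|<1$. Then $PQP$ is invertible on $H$. The operator $w=QP(PQP)^{-1/2}$ belongs to $\mathfrak E$ by (3), and $w^*w=P$, $ww^*\le Q$. Put $V=W^*w$. Statement 1 follows from (4).

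The bijection $X\sqcup X\to X$ gives $1\oplus1\sim1$. Lemma 3.2 with $A=P$ gives a net $Y$ with $Q_YPQ_Y$ invertible, so $Q_Y\precsim P$. By Lemma 3.3,
$$Q\sim Q_Y\precsim P\sim WeW^*.$$
The resulting partial isometry lies in $Q\mathfrak BQ$ and gives $s$. ∎

We keep this notation from now on.

## 4. Ideals: proof of Theorem B

### A partition of unity

The solvable factor $S$ of the Iwasawa decomposition of $G$ acts simply transitively on $\Omega$. Write $z=s_z0$ with $s_z\in S$. Since $S$ is amenable, its representation on $L^2(\Omega,\mu)$ has almost invariant unit vectors $\xi\ge0$ in $C_c(\Omega)$.

For such a vector, supported in $D(0,\rho)$, put
$$\varphi_x(z)=\xi(s_z^{-1}x),\qquad m(z,w)=\int\varphi_x(z)\varphi_x(w)\,d\mu(x).$$
Then $\varphi_x$ is supported in $D(x,\rho)$ and $m(z,z)=1$. If $\beta(z,w)\le R$, then $s_w^{-1}s_z$ lies in a fixed compact set. So, given $R$, we can choose $\xi$ to make $m$ as uniformly close to $1$ on $\{\beta\le R\}$ as we wish.

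For a Borel set $N$, define the weak integral
$$\Phi_N(B)=\int_NM_{\varphi_x}BM_{\varphi_x}\,d\mu(x).$$
It is a band operator. Since $\int\|\varphi_xf\|^2d\mu(x)=\|f\|^2$, Cauchy–Schwarz gives
$$\|\Phi_N(B)\|\le\sup_{x\in N}\|\chi_{D(x,\rho)}B\chi_{D(x,\rho)}\|.\tag{5}$$
The contraction $\Phi_\Omega$ multiplies kernels by $m$. By Schur's test and approximation, for each $A\in\mathfrak E$ and $\varepsilon>0$ we can choose $\xi$ so that
$$\|A-\Phi_\Omega(A)\|<\varepsilon.\tag{6}$$

### Proof of B(2)

**Step 1: $\mathcal I_{\mathcal F}$ is an ideal.** By Lemma 2.2, $\mathcal I_{\mathcal F}$ is the closure of the set of $PBP$, where $B$ is a band operator and $B=\chi_EB$ for some Borel $E\in\mathcal F$. Such operators $B$ form a two-sided ideal in the algebra of band operators. The claim follows from (4) and Lemma 2.1.

**Step 2: the inclusion $\subset$ in (1).** Suppose $f$ vanishes off $E$. For $z\notin N_R(E)$,
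$$|\widetilde{T_f}(z)|\le\|f\|_\infty\,v_\lambda(\Omega\setminus D(0,R)).$$
The right side tends to zero as $R\to\infty$. The condition in (1) is preserved under norm limits, so the inclusion follows.

The Berezin transform of $T_{\chi_{N_1(E)}}$ is at least $\kappa$ on $E$. Hence $E\in\mathcal F$ if and only if this operator lies in $\mathcal I_{\mathcal F}$. Therefore $\mathcal I_{\mathcal F}\subset\mathcal I_{\mathcal F'}$ if and only if $\mathcal F\subset\mathcal F'$.

**Step 3: the inclusion $\supset$ in (1).** Let $A$ belong to the right side, with $\|A\|\le1$. Fix $\varepsilon>0$, and choose $\xi$ and $\rho$ as in (6).

We claim that there is $\eta>0$ such that, for every contraction $C$ on $H$ and every $x\in\Omega$,
$$\sup_{D(x,1)}|\tilde C|\le\eta\quad\Longrightarrow\quad\|\chi_{D(x,\rho)}C\chi_{D(x,\rho)}\|\le\varepsilon.\tag{7}$$
By covariance we may take $x=0$. Let $C_j$ be contractions with $\tilde C_j\to0$ on $D(0,1)$. Every weak cluster point has Berezin transform zero on that ball, and hence is zero. So $C_j\to0$ weakly. Since $\chi_{D(0,\rho)}P$ is compact, the norms in (7) tend to zero. This proves the claim.

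Put $N=N_1(\{|\tilde A|>\eta\})\in\mathcal F$. By (5) and (7), $\|\Phi_{\Omega\setminus N}(A)\|\le\varepsilon$. Consequently
$$\|A-P\Phi_N(A)P\|\le2\varepsilon.$$
The band operator $\Phi_N(A)$ equals $\chi_{N_\rho(N)}\Phi_N(A)$, so $P\Phi_N(A)P\in\mathcal I_{\mathcal F}$. This proves (1).

**Step 4: every closed ideal occurs.** Let $\mathcal I$ be a closed ideal of $\mathcal T$. Let $\mathcal F$ consist of all subsets of the sets $N_R(\{|\tilde A|>\varepsilon\})$, with $A\in\mathcal I$ and $R,\varepsilon>0$. This family is closed under finite unions, because the Berezin transform of $A_1^*A_1+A_2^*A_2$ dominates $|\tilde A_1|^2+|\tilde A_2|^2$. It is thus a coarse ideal, and $\mathcal I\subset\mathcal I_{\mathcal F}$ by (1).

Let $\mathfrak J$ be the closed ideal of $\mathfrak B$ generated by $\mathcal I$. For $A\in\mathcal I$ we have $PBAB'P=(PBP)A(PB'P)$. Hence $P\mathfrak JP=\mathcal I$.

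Suppose $f\in L^\infty$ vanishes off $E=N_R(\{|\tilde A|>\varepsilon\})$, with $A\in\mathcal I$. Take a maximal $L$-separated subset $Y$ of $\{|\tilde A|>\varepsilon\}$, with $L$ as in Lemma 3.2. That lemma gives $Q_Y\in\mathfrak J$.

For any fine family, let $Q'\le Q^\delta$ be the sum of the $\xi_x\otimes\xi_x$ over those $x$ for which $E_x$ meets $E$. These indices lie within a bounded distance of $Y$, so a nearest-point map to $Y$ has fibres of bounded size. Thus $Q'$ is a finite sum of projections $\precsim Q_Y$, and $Q'\in\mathfrak J$. It follows that
$$PM_fQ^\delta P=PM_fQ'P\in\mathcal I.$$
Letting $\delta\to0$ gives $T_f\in\mathcal I$, by Lemma 3.1. Hence $\mathcal I=\mathcal I_{\mathcal F}$. ∎

### Proof of B(3)

The kernels $m$, restricted to $X$, are positive definite, have finite propagation, and approximate $1$ uniformly on each set $\{\beta\le R\}$. This means that $X$ has *property A*, which implies that $C_u^*(X)$ is nuclear [BO, Theorem 5.5.7]. Its corner $\mathcal T$ is therefore nuclear.

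Proposition 3.4 gives $e\oplus e\le1\oplus1\sim1\precsim e$. So $\mathcal T$ contains two isometries with orthogonal ranges, which excludes a tracial state.

The quotient by a maximal ideal is simple and unital. It contains two such isometries, so it is not a matrix algebra. Hence $\mathcal T$ is not of type I. ∎

## 5. Classification: proof of Theorem A

**Independence of the weight.** The measure $\mu$ depends on $\lambda$ only through a constant. We may therefore regard all the spaces $H_\lambda=h^{(\lambda+p)/2}A^2_\lambda$ as subspaces of $L^2(h^{-p}dv)$. The algebras $\mathfrak B$ and $\mathfrak E$ do not depend on $\lambda$, and $\mathcal T_\lambda=P_\lambda\mathfrak BP_\lambda$.

By Faraut–Korányi [FK], applied to each factor, the polynomials decompose into spaces $\mathcal P_{\mathbf m}$ that are orthogonal for every weight. Here $\mathbf m=(m_{ij})$ consists of one partition for each factor, with $1\le j\le r_i$. On $\mathcal P_{\mathbf m}$,
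$$\int f\,\overline{f'}\,h^\lambda dv=\gamma_{\mathbf m}(\lambda)\langle f,f'\rangle_F,\qquad
\gamma_{\mathbf m}(\lambda)=\frac{C(\lambda)}{\prod_{i,j}\Gamma\big(\lambda_i+p_i+m_{ij}-(j-1)a_i/2\big)}.$$
The Fischer product $\langle\cdot,\cdot\rangle_F$ is independent of $\lambda$, the constant $C(\lambda)>0$ is independent of $\mathbf m$, and all arguments of $\Gamma$ are positive.

Let $\Lambda:H_\lambda\to H_{\lambda'}$ be the unitary given by
$$\gamma_{\mathbf m}(\lambda)^{-1/2}h^{(\lambda+p)/2}f\ \longmapsto\ \gamma_{\mathbf m}(\lambda')^{-1/2}h^{(\lambda'+p)/2}f\qquad(f\in\mathcal P_{\mathbf m}).$$
On the $\mathbf m$-th summand, $P_{\lambda'}P_\lambda=\theta_{\mathbf m}\Lambda$, where
$$\theta_{\mathbf m}=\frac{\gamma_{\mathbf m}((\lambda+\lambda')/2)}{\sqrt{\gamma_{\mathbf m}(\lambda)\gamma_{\mathbf m}(\lambda')}}\ \ge\ \frac{C((\lambda+\lambda')/2)}{\sqrt{C(\lambda)C(\lambda')}}>0.$$
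The inequality is the log-convexity of $\Gamma$, and the lower bound is independent of $\mathbf m$. So $P_\lambda P_{\lambda'}P_\lambda$ is invertible on $H_\lambda$, and
$$\Lambda=P_{\lambda'}P_\lambda(P_\lambda P_{\lambda'}P_\lambda)^{-1/2}\in\mathfrak E.\tag{8}$$
Therefore $\Lambda\mathcal T_\lambda\Lambda^*=\mathcal T_{\lambda'}$. On the ball, $\Lambda$ matches the normalized monomials.

A biholomorphism induces a unitary equivalence of the unweighted Toeplitz algebras. This proves the "if" part.

**Recovery of the domain.** We use two rigidity theorems.

- Uniformly locally finite metric spaces with Morita equivalent uniform Roe algebras are coarsely equivalent ([BBFKVW]; for spaces with property A, [ŠW]).
- Quasi-isometric symmetric spaces of noncompact type become isometric after their irreducible factors are rescaled [KL, Corollary 1.1.4].

Suppose $\mathcal T_\lambda(\Omega)\cong\mathcal T_{\lambda'}(\Omega')$. By Proposition 3.4 and the first theorem, $\Omega$ and $\Omega'$ are coarsely equivalent. Being geodesic spaces, they are quasi-isometric. By the second theorem, their irreducible factors agree up to order and scaling. Cartan's classification then shows that the corresponding factors are biholomorphic. ∎

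## 6. K-theory: proof of Theorem C(1)

Let $\Omega=\mathbb B^n$. Since $e$ is full, $K_*(\mathcal T)\cong K_*(\mathcal R)$, with $[1]$ corresponding to $[e]$.

**The groups.** Let $\Gamma$ be a torsion-free cocompact lattice in $SU(n,1)$, which exists by Borel's theorem. The orbit $\Gamma0$ is a net. Lemma 3.3 and [BO, Proposition 5.1.3] give
$$\mathcal R\cong C_u^*(\Gamma)\cong\ell^\infty(\Gamma)\rtimes_r\Gamma.$$
We use two published results. For surface groups, compare the computation in [LW].

- For a $\Gamma$-C\*-algebra $B$ there is a natural homological spectral sequence $E^2_{ij}=H_i(\Gamma;K_j(B))\Rightarrow K_{i+j}(B\rtimes_r\Gamma)$. This is [Ka, §6.10] together with the theorem that Kasparov's $\gamma$-element is $1$ for $SU(n,1)$ [JK]. It extends to nonseparable $B$ by direct limits.
- For a hyperbolic group, $H^j(\Gamma;\ell^\infty(\Gamma,\mathbb R))=0$ for all $j\ge2$ [Mi].

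We have $K_0(\ell^\infty(\Gamma))=\ell^\infty(\Gamma,\mathbb Z)=:M$ and $K_1(\ell^\infty(\Gamma))=0$. In the exact sequence
$$0\to M\to\ell^\infty(\Gamma,\mathbb R)\to\operatorname{Map}(\Gamma,\mathbb R/\mathbb Z)\to0,$$
the last module is coinduced, and the map on invariants $\mathbb R\to\mathbb R/\mathbb Z$ is onto. Hence $H^j(\Gamma;M)\cong H^j(\Gamma;\ell^\infty(\Gamma,\mathbb R))$ for $j\ge1$. Also $H^0(\Gamma;M)=\mathbb Z$.

To compute $H^1$, embed $\ell^\infty(\Gamma,\mathbb R)$ in the coinduced module $\operatorname{Map}(\Gamma,\mathbb R)$. This identifies $H^1$ with the functions that differ boundedly from each of their translates, modulo bounded functions. These are the Lipschitz functions for a word metric, modulo bounded ones. Restriction to $\Gamma0$ and Lipschitz extension identify this group with $\mathrm{Lip}/(\mathrm{Lip}\cap L^\infty)$.

Poincaré duality for the closed oriented manifold $\Gamma\backslash\mathbb B^n$ gives $H_i(\Gamma;M)\cong H^{2n-i}(\Gamma;M)$. So the only nonzero terms $E^2_{ij}$ have $j$ even and $i\in\{2n-1,2n\}$. All differentials vanish, and each total degree has just one nonzero term. Hence
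$$K_0(\mathcal R)\cong\mathbb Z,\qquad K_1(\mathcal R)\cong\mathrm{Lip}/(\mathrm{Lip}\cap L^\infty).$$

**The generator.** Write $\equiv$ for equality modulo compact operators. Let $f\in C(\overline{\mathbb B^n})$, and let $m_f$ be multiplication by $f$ on $\ell^2(X)$.

For fixed $R$, the oscillation of $f$ on $D(z,R)$ tends to zero as $|z|\to1$. For $B\in\mathfrak E_0$, the commutator $[M_f,B]$ has kernel $(f(z)-f(w))b(z,w)$. It is therefore a Hilbert–Schmidt operator plus an operator of arbitrarily small norm. So $M_f$ commutes with $\mathfrak E$ modulo compacts. In the same way, $m_f$ commutes with $\mathcal R$ modulo compacts.

The vectors $(f-f(x))\xi_x$ are orthogonal and tend to zero, so $M_fW\equiv Wm_f$. Since $WV\in\mathfrak E$, we obtain
$$VT_fV^*\equiv e\,m_f\,e.\tag{9}$$

Let $u$ be a continuous matrix function on $\overline{\mathbb B^n}$ that is unitary on the sphere. For a projection $e'$ in a matrix algebra over $\mathcal R$, the compression of $1\otimes m_u$ to the range of $e'\otimes1$ is Fredholm. Its index defines a biadditive pairing
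$$\langle\cdot,\cdot\rangle:K_0(\mathcal R)\times K^1(\partial\mathbb B^n)\to\mathbb Z.$$

Choose $u$ to generate $K^1(\partial\mathbb B^n)\cong\mathbb Z$. Venugopalkrishna's index theorem [Ve] gives $\operatorname{ind}T_u=\pm1$ for $\lambda=0$. By (8), the same holds for every weight. Hence $\langle[e],[u]\rangle=\pm1$ by (9).

Thus $\langle\cdot,[u]\rangle$ maps $K_0(\mathcal R)\cong\mathbb Z$ onto $\mathbb Z$. It is an isomorphism, and $[e]$ is a generator. The unit of $M_j(\mathcal T)$ has class $j$ times a generator, which distinguishes these algebras. ∎

## 7. Automorphisms: proof of Theorem C(2) and C(3)

For now $\Omega$ is arbitrary.

**Lemma 7.1.** *There is an isomorphism*
$$\{[\theta]\in\operatorname{Out}(\mathcal R):\theta_*[e]=[e]\}\ \cong\ \operatorname{Out}(e\mathcal Re).$$
*It sends $[\theta]$ to the class of $a\mapsto v\theta(a)v^*$, where $v\in\mathcal R$ satisfies $v^*v=\theta(e)$ and $vv^*=e$.*

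*Proof.* Cuntz's theorem says that full, properly infinite projections with the same $K_0$-class are equivalent ([Cu]; see [Rø, Proposition 4.1.4]). Since $1\sim1\oplus1$, it applies to all projections $e'\in\mathcal R$ with $1\precsim e'$. In particular, $v$ exists.

Two choices of $v$ differ by a unitary of $e\mathcal Re$. If $\theta=\operatorname{Ad}w$, we may take $v=ew^*$, which gives the identity. The construction respects composition, so it defines a homomorphism.

*Injectivity.* If the resulting automorphism is inner, adjust $v$ so that $\theta(a)=v^*av$ on $e\mathcal Re$. For $x\in\mathcal R$,
$$\theta(x)=\theta(s^*)\,\theta(sxs^*)\,\theta(s)=wxw^*,\qquad w=\theta(s^*)v^*s.$$
We have $ww^*=\theta(1)=1$ and $w^*w=s^*v\,\theta(ss^*)\,v^*s=1$. So $\theta$ is inner.

*Surjectivity.* Let $\alpha\in\operatorname{Aut}(e\mathcal Re)$. The relations $e\precsim ss^*$ and $ss^*\sim ss^*\oplus ss^*$ hold over $e\mathcal Re$. Applying $\alpha$ gives $1\precsim e\precsim\alpha(ss^*)$ and $[\alpha(ss^*)]=0=[1]$. By Cuntz's theorem there is an isometry $t\in\mathcal R$ with $tt^*=\alpha(ss^*)$. Define
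$$\theta(x)=t^*\alpha(sxs^*)t,\qquad v=\alpha(es^*)t.$$
Here $es^*\in e\mathcal Re$, since $s=es$. The map $\theta$ is an automorphism of $\mathcal R$, and $vv^*=e$, $v^*v=\theta(e)$. For $a\in e\mathcal Re$, the identity $sas^*=(se)a(es^*)$ gives $\theta(a)=v^*\alpha(a)v$. ∎

Let $\mathrm{QI}(\Omega)$ be the group of quasi-isometries of $\Omega$ modulo bounded distance. Every class is represented by a bijection of $X$. Indeed, a quasi-isometry maps a sufficiently sparse net bijectively onto a net, and Lemma 3.3 identifies both nets with $X$.

For a bijection $\phi$ of $X$, let $\Pi_\phi\delta_x=\delta_{\phi x}$. Braga and Vignati [BV, Theorem A] prove the following for uniformly locally finite spaces with property A: the map $\phi\mapsto\theta_\phi=\operatorname{Ad}\Pi_\phi$ is an isomorphism from the bijective coarse equivalences, modulo bounded distance, onto $\operatorname{Out}(C_u^*(X))$. Together with Lemma 7.1, this gives
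$$\operatorname{Out}(\mathcal T)\cong\{\phi\in\mathrm{QI}(\Omega):(\theta_\phi)_*[e]=[e]\}.\tag{10}$$

**Proof of C(2).** A quasi-isometry $\phi$ of $\mathbb B^n$ has a boundary homeomorphism $\sigma$: if $x\to\zeta\in\partial\mathbb B^n$, then $\phi x\to\sigma\zeta$. The map $\phi\mapsto\sigma$ is an isomorphism from $\mathrm{QI}(\mathbb B^n)$ onto the quasisymmetric group of the sphere with its Korányi (visual) metric [Pa, BS].

If $f'=f\circ\sigma^{-1}$ on the sphere, then $f\circ\phi^{-1}-f'$ tends to zero at infinity on $X$. Hence
$$\theta_\phi(m_f)\equiv m_{f'}.\tag{11}$$
Unitary invariance of the index gives
$$\big\langle(\theta_\phi)_*[e],\,[u\circ\sigma^{-1}]\big\rangle=\langle[e],[u]\rangle.$$
Since $[u\circ\sigma^{-1}]=(\deg\sigma)[u]$, Section 6 shows that $(\theta_\phi)_*[e]=(\deg\sigma)[e]$. So the right side of (10) is $\mathrm{QS}^+$.

Let $\alpha$ correspond to $\phi$. By (9), (11), and the fact that $m_{f'}$ commutes with $v$ modulo compacts,
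$$V\alpha(T_f)V^*\equiv v\,m_{f'}\,v^*\equiv e\,m_{f'}\,e\equiv VT_{f'}V^*.$$
This property determines $\sigma$, because a Toeplitz operator with continuous symbol is compact only when the symbol vanishes on the sphere. ∎

**Proof of C(3).** For $\Omega$ irreducible of rank at least two, every quasi-isometry is at bounded distance from a unique isometry [KL, Theorem 1.1.3]. Every isometry is holomorphic or antiholomorphic. It therefore suffices to show that (10) sends $\operatorname{Ad}U_g$ to $g$ for each $g\in\operatorname{Aut}(\Omega)$.

On $L^2$, the operator $U_g$ is composition with $g^{-1}$ followed by multiplication by a unimodular function. So it normalizes $\mathfrak B$. Choose a bijection $\phi$ of $X$ at bounded distance from $g$. With $w=WV$, put
$$v=VU_gV^*\Pi_\phi^*=W^*\,\big(w\,U_gw^*U_g^*\big)\,\big(U_gW\Pi_\phi^*\big).$$
The middle factor lies in $\mathfrak B$. The last factor sends $\delta_x$ to a function supported within a bounded distance of $x$. Hence $v\in\mathcal R$.

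Moreover $vv^*=e$, $v^*v=\theta_\phi(e)$, and $v\,\theta_\phi(VAV^*)\,v^*=VU_gAU_g^*V^*$ for $A\in\mathcal T$. This is the required identification. ∎

## 8. Proof of Theorem D

By [BHV, Theorem 4.3 and Lemma 4.8], every element of $\mathcal A$ is uniquely of the form $(T_c^{\lambda_k}+Z_k)$ with $\|Z_k\|\to0$. The map $\nu$ sending it to $c$ is a \*-homomorphism onto BUC. We must show that $\ker\nu$ is the whole $c_0$-direct sum of the $\mathcal T_{\lambda_k}$.

**The levels are independent.** We claim that $\ker\iota_k+\ker\iota_l=\mathcal A$ for $k<l$. Both maps are onto, by Theorem B(1). If the claim fails, there are unital \*-homomorphisms $\pi_k,\pi_l$ into a nonzero C\*-algebra such that
$$\pi_k(T_c^{\lambda_k})=\pi_l(T_c^{\lambda_l})\qquad(c\in\mathrm{BUC}).\tag{12}$$

Choose a nonzero continuous radial function $0\le\psi\le1$ that is nonincreasing in $|z|$ and supported in $D(0,1)$. The eigenvalue of $T_\psi^{\lambda_k}$ on homogeneous polynomials of degree $j$ is the mean of $\psi$ against $x^{j+d-1}(1-x)^{\lambda_k}dx$, where $x=|z|^2$. By Chebyshev's integral inequality, this mean decreases in $j$ and strictly increases in $k$. Hence
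$$t_k:=\|T_\psi^{\lambda_k}\|=\int\psi\,dv_{\lambda_k}<t_l.$$
Fix $t\in(t_k,t_l)$.

Let $Y$ be an $L$-separated net. Put $c=\sum_{y\in Y}\psi_y\in\mathrm{BUC}$, where $\psi_y$ is the translate of $\psi$ centred at $y$. Work at weight $\lambda_k$. For $L>R+3$, the operator $M_{\sqrt c}P_RM_{\sqrt c}$ is block diagonal over the balls $D(y,1)$. Therefore
$$\|T_c^{\lambda_k}\|=\|M_{\sqrt c}PM_{\sqrt c}\|\le t_k+2\|P-P_R\|<t$$
for large $R$ and $L$. So the positive part $(T_c^{\lambda_k}-t)_+$ is zero.

On the other hand, the Berezin transform of $(T_c^{\lambda_l}-t)_+$ is at least $t_l-t>0$ on the net $Y$. By Theorem B(2), this operator lies in no proper closed ideal. Its image under $\pi_l$ is thus nonzero, contradicting (12).

**Each level lies in $\mathcal A$.** Fix $k$. The closed ideal $\iota_k(\ker\nu)$ contains all commutators of $\mathcal T_{\lambda_k}$. That algebra has no characters, by Theorem B(3), so the ideal is the whole algebra. Choose $a\in\ker\nu$ with $\iota_k(a)=1$.

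Only finitely many $l\ne k$ have $\|\iota_l(a)\|>1/2$. For each of them, the claim and functional calculus give a contraction $b_l\in\ker\iota_l$ with $\iota_k(b_l)=1$. The powers of $a\prod_lb_l$ converge in norm to the projection onto the $k$-th coordinate. Hence $\mathcal A$ contains all of $\mathcal T_{\lambda_k}$ in that coordinate, and $\ker\nu$ is the whole $c_0$-direct sum.

An irreducible representation of $\mathcal A$ either vanishes on $\ker\nu$ or is nonzero on one of these central coordinate projections. In the first case it is a character of BUC. In the second it factors through the corresponding $\iota_k$. ∎
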